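# Add noise, then denoise: short proofs of the Bernoulli theorem and of Talagrand's majorizing measure bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the two principal theorems of Talagrand's *Constructions of majorizing measures, Bernoulli processes and cotype* with one device: a Markov chain that alternately adds noise and removes it. The decomposition theorem for Bernoulli processes is obtained in its strongest form, the Bednorz–Latała theorem, in about two pages and with explicit constants. The theorem on majorizing measures for 2-convex sets takes about one page. We also prove the Gaussian majorizing measure theorem, so no result from the theory of chaining is assumed.

## 1. Introduction

For a nonempty bounded set $T\subset\mathbb R^n$, put
$$b(T)=\mathbb E\sup_{t\in T}\langle t,\varepsilon\rangle,\qquad g(T)=\mathbb E\sup_{t\in T}\langle t,G\rangle,$$
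where $\varepsilon$ is uniform on $\{-1,1\}^n$ and $G$ is standard Gaussian. Let $B_p$ be the unit ball of $\ell_p^n$. As in [T94], define
$$\gamma_{\alpha,\beta}(T,d)=\inf_\mu\sup_{x\in T}\left(\int_0^\infty\rho^{\beta-1}\Big(\log\frac1{\mu(B(x,\rho))}\Big)^{\alpha\beta}d\rho\right)^{1/\beta},\qquad \gamma_\alpha=\gamma_{\alpha,1}.$$
Here $\mu$ ranges over probability measures on $T$, balls are closed, and $d$ is Euclidean unless specified. The functional $\gamma_{1/2}$ is usually called $\gamma_2$ today. The letter $K$ denotes a constant, universal unless stated otherwise.

**Theorem A.** For every nonempty bounded $T\subset\mathbb R^n$ there is $U\subset\mathbb R^n$ with
$$T\subset U+81\,b(T)B_1,\qquad g(U)\le 56\,b(T).$$

**Theorem B.** For every nonempty bounded $T\subset\mathbb R^n$, we have $\gamma_{1/2}(T)\le Kg(T)$.

**Theorem C.** Let $T,V$ be balanced convex sets in a vector space, with gauges $\|\cdot\|$ and $|\cdot|$ respectively. Let $p\ge2$ and $\eta>0$, and suppose that $\|\cdot\|$ is $p$-convex:
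$$\|y\|,\|z\|\le1\quad\Longrightarrow\quad \Big\|\frac{y+z}2\Big\|\le1-\eta\|y-z\|^p. \tag{1}$$
Let $N(T,\rho V)$ be the least number of translates of $\rho V$ that cover $T$. Then, for every $\alpha>0$,
$$\gamma_{\alpha,p}(T,|\cdot|)\le K(\alpha,p,\eta)\,\sup_{\rho>0}\rho\,\big(\log N(T,\rho V)\big)^\alpha .$$

Since $B_1\subset B_p$, Theorems A and B give Theorem 1.4 of [T94], with a constant independent of $p$ and including the endpoint $p=1$. Theorem C with $p=2$ is Theorem 1.1 of [T94]. Section 6 adds short proofs of Theorem 1.2 and of the cotype theorem, Theorem 1.5, of that paper.

### Previous proofs

Talagrand [T94] proved the decomposition with $B_p$, $p>1$, and asked about $p=1$. Bednorz and Latała [BL] settled that case. Bednorz, Martynek and Meller [BMM] recently shortened their partition construction. The shortened proof still uses Sudakov minoration, concentration, a coordinate-removal principle and the partition criterion of [BL].

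The simplest proof I have seen is that of Liu and Zadik [LZ]. It has four stages.

1. The width $b(T)$ controls the error, integrated over all noise levels, of an estimator of $x\in T$ observed in Cauchy noise.
2. For each prior on $T$, the Bayes risk controls a rate–distortion integral. This uses posterior replicas and a new information–estimation inequality for the Cauchy channel.
3. The rate–distortion integral yields a decomposition adapted to the prior.
4. A minimax argument produces one decomposition for all of $T$.

Their method also gives a prescribed-law theorem, which is not considered here. They report an independent proof generated by an OpenAI model [O]. I have not had access to it, and my comparisons do not cover it.

Theorem B is due to Talagrand [T87]. For later short proofs, see [T94, vH, L, Z]. Theorem C is due to Talagrand, who proves it by a greedy partitioning scheme [T94, T21]. Van Handel [vH] derives it from interpolation and a contraction principle, itself proved by constructing partitions.

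### What is new

Apart from the numerical constants, the statements are known. The contribution is the method of proof.

For Theorem A we keep the idea of stage 1. Lemma 2 below, proved in full, is a variant of [LZ, Section 3] in which randomizing the estimator turns their inequality into an identity. The new step is to **feed the estimator its own output**. This produces a single reference measure that serves all $x\in T$ at once. Stage 2 is replaced by the three-line proof of Lemma 1, stage 3 becomes the explicit formula (7), and stage 4 disappears. There is no prior, information–estimation inequality, rate–distortion function or minimax theorem. None of the tools of [BL, BMM] listed above is needed either.

For Theorems B and C, the laws of such a chain give the majorizing measure directly, without partitions or duality.

Several other ingredients have precedents.

- The comparison in Lemma 1 is akin to the variational bound for diffusion models [SWMG].
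- Using the Gibbs inequality at every scale is in the spirit of PAC-Bayesian chaining [AB].
- Stopping a coordinate at its first bad scale comes from [T94, Section 4]. Truncated increments also appear in [HWW].
- The Gaussian potential in Section 4 is the one behind the width formulas of [PZ, Z].
- The minimal-norm function and midpoint argument in Section 5 come from [T94, Section 3].

## 2. The chain

Write $\mathrm{KL}$ for relative entropy, identifying a random variable with its law. We use three textbook facts [PW]: the chain rule, the fact that applying a common Markov kernel cannot increase $\mathrm{KL}$, and the Gibbs inequality
$$\mathbb E_Pf\le \mathrm{KL}(P\|Q)+\log\mathbb E_Qe^f\qquad(f\text{ measurable and bounded above}). \tag{2}$$

Fix a random vector $Z$ in $\mathbb R^n$, the *noise*, and a Markov kernel $R$ on $\mathbb R^n$, the *denoiser*. Write $R(y)$ for a sample from the kernel at $y$. Throughout the paper, $r_k=2^{-k}r_0$ for a suitable $r_0>0$.

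Consider two laws for a sequence $X_0=0,X_1,X_2,\dots$, with fresh noise $Z^k$ and fresh sampling at every step:
$$P_x:\quad X_k=R(x+r_kZ^k),\qquad\qquad Q:\quad X_k=R(X_{k-1}+r_kZ^k).$$
Under $P_x$, the $X_k$ are independent estimates of the point $x$. The Markov chain $Q$ does not depend on $x$.

Write $\mathbb E_x$ for expectation under $P_x$, and put
$$\ell(a)=\mathrm{KL}(Z\,\|\,Z+2a),\qquad D_k=\mathbb E_x\,\ell\Big(\frac{X_k-x}{r_k}\Big).$$
Let $H_k$ be the relative entropy of the law of $(X_0,\dots,X_k)$ under $P_x$ with respect to its law under $Q$.

**Lemma 1.** $\displaystyle\sum_{k\ge0}r_kH_{k+1}\le2\sum_{k\ge0}r_kD_k$.

*Proof.* Given $X_0,\dots,X_k$, the two laws of $X_{k+1}$ are the images under $R$ of $x+r_{k+1}Z$ and $X_k+r_{k+1}Z$. Their relative entropy is therefore at most $\ell((X_k-x)/r_k)$. By the chain rule, $H_{k+1}\le D_0+\dots+D_k$. Now use $\sum_{k\ge j}r_k=2r_j$. ∎

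If $Z$ is standard Gaussian, then $\ell(a)=2\|a\|_2^2$. If $Z$ has independent Cauchy coordinates, of density $1/(\pi(1+z^2))$, then
$$\ell(a)=\sum_{i=1}^n\log(1+a_i^2). \tag{3}$$
To see this classical formula, apply the Poisson formula for the upper half-plane, at the point $\mathrm i$, to the harmonic function $w\mapsto\log|w-c+\mathrm i|^2$. It gives $\mathbb E\log(1+(Z_1-c)^2)=\log(4+c^2)$. Subtract the case $c=0$ from the case $c=2a_i$.

## 3. Proof of Theorem A

Translations and closed convex hulls do not change $b$ or $g$. So assume that $T$ is compact and convex, contains $0$, and is not a single point. Then $b:=b(T)>0$. In this section $Z$ has independent Cauchy coordinates.

### The denoiser

Let $\Phi(y)=\min_{t\in T}\|y-t\|_1$. This function is convex, and $\Phi(y)-\|y\|_1$ is bounded. Hence, with the other coordinates fixed, the right derivative $\partial_i\Phi$ increases from $-1$ to $1$ as $y_i$ runs through $\mathbb R$. So $(1+\partial_i\Phi)/2$, viewed as a function of $y_i$, is a distribution function.

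Let $R_i(y)$ have this distribution, independently for different $i$. This defines a Markov kernel, because $\partial_i\Phi$ is Borel. By construction, *the law of $R_i(y)$ does not depend on $y_i$*, and
$$\partial_i\Phi(y)=\mathbb E\operatorname{sgn}\big(y_i-R_i(y)\big),\qquad\text{where }\operatorname{sgn}0=1. \tag{4}$$

**Lemma 2.** For $x\in T$, the function $D(r)=\mathbb E\,\ell\big((R(x+rZ)-x)/r\big)$ is nonincreasing, and
$$\int_0^\infty D(r)\,dr=\pi b. \tag{5}$$

*Proof.* Following [LZ], consider the random function
$$h(r)=r\|Z\|_1-\Phi(x+rZ)=\max_{t\in T}\big(\|rZ\|_1-\|rZ-(t-x)\|_1\big),\qquad r\ge0.$$
It is continuous and concave, and $h(0)=0$. Almost surely it equals $\max_{t\in T}\langle t-x,\operatorname{sgn}Z\rangle$ for all large $r$. Hence its right derivative $h'$ is nonnegative and nonincreasing, and $\mathbb E\int_0^\infty h'=b$. It remains to show that $D(r)=\pi\,\mathbb Eh'(r)$.

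Fix $r>0$ and put $A=(R(x+rZ)-x)/r$. A convex function is differentiable almost everywhere, so almost surely
$$h'(r)=\sum_i\big(|Z_i|-Z_i\,\partial_i\Phi(x+rZ)\big).$$
By (4),
$$\mathbb Eh'(r)=\sum_i\mathbb E\big[\,|Z_i|-Z_i\operatorname{sgn}(Z_i-A_i)\big].$$
The bracket equals $2|Z_i|$ when $Z_i$ lies between $0$ and $A_i$, and vanishes otherwise. Moreover, $A_i$ is independent of $Z_i$. So the $i$-th term is
$$\mathbb E\int_0^{|A_i|}\frac{2z\,dz}{\pi(1+z^2)}=\frac1\pi\,\mathbb E\log(1+A_i^2).$$
Sum over $i$ and use (3). ∎

Choose $r_0$ so large that $\|x\|_\infty\le r_0$ and $\|x\|_2^2/r_0\le(7-2\pi)b$ for all $x\in T$. We have $D_0\le\|x\|_2^2/r_0^2$. For $k\ge1$, monotonicity gives $r_kD_k=r_kD(r_k)\le2\int_{r_{k+1}}^{r_k}D$. Thus
$$\sum_{k\ge0}r_kD_k\le\frac{\|x\|_2^2}{r_0}+2\pi b\le7b\qquad(x\in T). \tag{6}$$

### The decomposition

Let $\Delta_k$ be the vector $X_{k+1}-X_k$ with each coordinate truncated to the nearest point of $[-\frac32r_k,\frac32r_k]$. Define
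$$u(x)=\mathbb E_x\sum_{k\ge0}\Delta_k,\qquad U=u(T). \tag{7}$$
Write $e_{k,i}=|X_{k,i}-x_i|/r_k$. Then $e_{0,i}\le1$ and $D_k=\mathbb E_x\sum_i\log(1+e_{k,i}^2)$.

**The $\ell_1$ bound.** Fix $i$. If $e_{k,i}\le1$ and $e_{k+1,i}\le1$, then coordinate $i$ is not truncated at step $k$. So if $e_{k,i}\le1$ for all $k$, the series $\sum_k\Delta_{k,i}$ telescopes to $x_i$.

Otherwise, let $m\ge1$ be the first index with $e_{m,i}>1$. The terms with $k<m-1$ sum to $X_{m-1,i}$, so
$$\Big|x_i-\sum_k\Delta_{k,i}\Big|\le r_{m-1}+\sum_{k\ge m-1}\tfrac32r_k=8r_m .$$
In both cases the left side is at most $\frac8{\log2}\sum_kr_k\log(1+e_{k,i}^2)$. Sum over $i$, take expectations and use (6):
$$\|x-u(x)\|_1\le\frac{56\,b}{\log2}\le81\,b .$$

**The Gaussian bound.** We have
$$|\Delta_{k,i}|/r_k\le\min(e_{k,i},\tfrac32)+\min(e_{k+1,i},\tfrac32).$$
Also $\min(s,\frac32)^2\le2\log(1+s^2)$ for $s\ge0$, by concavity of the logarithm. Hence
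$$\mathbb E_x\|\Delta_k\|_2^2\le4r_k^2\,(D_k+D_{k+1}).$$

For $w\in\mathbb R^n$, put
$$M_k(w)=\mathbb E_Q\exp\Big(\frac{\langle\Delta_k,w\rangle}{r_k}-\frac{\|\Delta_k\|_2^2}{2r_k^2}\Big).$$
This quantity does not depend on $x$. The exponent is a function of $(X_k,X_{k+1})$, bounded in absolute value by $2\|w\|_1+2n$. This bound justifies the sums and expectations below. By (2),
$$\langle\mathbb E_x\Delta_k,w\rangle\le r_k\big(H_{k+1}+2D_k+2D_{k+1}+\log M_k(w)\big).$$
Sum over $k$, using Lemma 1 and (6):
$$\sup_{x\in T}\langle u(x),w\rangle\le(2+2+4)\cdot7b+\sum_kr_k\log M_k(w).$$
Now take $w=G$. Fubini's theorem gives $\mathbb EM_k(G)=1$, so $\mathbb E\log M_k(G)\le0$ by Jensen's inequality. Therefore $g(U)\le56\,b$. ∎

## 4. Proof of Theorem B

Our chains need not stay in $T$, so we first move their laws onto $T$. Let $T$ be a separable subset of a pseudometric space, and let $\nu_0,\nu_1,\dots$ be probability measures on that space. Then there is a probability measure $\mu$ on $T$ with
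$$\mu(B(x,3\rho))\ge2^{-k-1}\nu_k(B(x,\rho))\qquad(x\in T,\ k\ge0,\ \rho\ge r_k). \tag{8}$$
Indeed, fix a dense sequence in $T$. Let $\mu_k$ be the image of $\nu_k$ under the map that sends $y$ to the first term of the sequence within distance $d(y,T)+r_k$ of $y$. Take $\mu=\sum_k2^{-k-1}\mu_k$.

**Lemma 3.** Let $T\subset\mathbb R^n$ have diameter at most $r_0$, and let $\nu_k$ be probability measures on $\mathbb R^n$. Suppose that for each $x\in T$ there are random vectors $Y_k$ such that the numbers
$$a_k=r_k^{-2}\,\mathbb E\|Y_k-x\|_2^2+\mathrm{KL}(Y_k\|\nu_k)$$
satisfy $\sum_{k\ge0}r_ka_k\le S$. Then $\gamma_{1/2}(T)\le K(S+r_0)$.

*Proof.* Take $\mu$ from (8) and fix $x$. By (2),
$$\int e^{-\|y-x\|_2^2/r_k^2}\,d\nu_k(y)\ge e^{-a_k}.$$
Put $c_k=a_k+k+2$ and $\rho_k=r_k\sqrt{c_k}$. Then $\nu_k(B(x,\rho_k))\ge e^{-a_k}-e^{-c_k}\ge\frac12e^{-a_k}$, so $\mu(B(x,3\rho_k))\ge e^{-c_k}$.

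Since $\rho_0\ge r_0$ and $\rho_k\to0$, every $\rho\in(0,r_0]$ satisfies $3\rho_{k+1}\le\rho\le3\rho_k$ for some $k$. Therefore
$$\int_0^\infty\sqrt{\log\frac1{\mu(B(x,\rho))}}\,d\rho\le\sum_k3\rho_k\sqrt{c_{k+1}}\le\frac32\sum_kr_k(c_k+c_{k+1})\le K(S+r_0).\qquad∎$$

To prove Theorem B, assume $0\in T$ and let $r_0=\operatorname{diam}T>0$. Considering two-point subsets shows that $r_0\le\sqrt{2\pi}\,g(T)$. Take Gaussian noise, and let $R$ be the Euclidean projection onto the closed convex hull $C$ of $T$.

For $x\in T$, put
$$h(r)=\mathbb E\max_{t\in C}\Big(\langle t-x,G\rangle-\frac{\|t-x\|_2^2}{2r}\Big)\in[0,g(T)].$$
The maximum is attained at $t=R(x+rG)$. Using this same point in $h(2r)$ gives, for $k\ge1$,
$$h(r_{k-1})-h(r_k)\ge\frac{\mathbb E_x\|X_k-x\|_2^2}{4r_k}=\frac{r_kD_k}8 .$$
Since $D_0\le2$, it follows that $\sum_kr_kD_k\le2r_0+8g(T)\le Kg(T)$.

Apply Lemma 3 with $Y_k=X_k$ under $P_x$, and with $\nu_k$ the law of $X_k$ under $Q$. Then $a_k\le D_k+H_{k+1}$, so Lemma 1 allows $S=Kg(T)$. ∎

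## 5. Proof of Theorem C

In this section $K$ may depend on $\alpha,p,\eta$. By homogeneity, it suffices to prove $\gamma_{\alpha,p}(T,|\cdot|)\le K$ under the assumption
$$\log N(T,\rho V)\le\rho^{-1/\alpha}\qquad(\rho>0).$$
Then $T$ is totally bounded for $|\cdot|$. Its diameter is at most $r_0:=2(\log2)^{-\alpha}$, because $N(T,\rho V)=1$ for $\rho>r_0/2$. We work in the span of $T$, where both gauges are finite. Balls and nets refer to $|\cdot|$.

**The noise.** For each integer $j\ge1$, the set $j^\alpha T$ is covered by at most $\exp(8^{1/\alpha}j)$ translates of $V/8$. So it contains a $\frac14$-net of at most that size. Choose $j$ with probability $2^{-j}$, and let $Z$ be a uniform point of the $j$-th net. Any vector $w$ lies in $j^\alpha T$ for $j=\lfloor\|w\|^{1/\alpha}\rfloor+1$. Hence
$$\mathbb P\big(|Z-w|\le\tfrac14\big)\ge\exp\big(-K(1+\|w\|^{1/\alpha})\big). \tag{9}$$

**The denoiser.** Let $R_k(y)$ be a point of $B(y,2r_k)$ that minimizes $\|\cdot\|$ on this ball to within $2^{-k}$. With independent copies $Z^k$ of $Z$, define
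$$X_0=0,\qquad X_{k+1}=R_k(X_k)+r_kZ^k .$$
Each $X_k$ takes countably many values. Let $\mu$ be obtained from their laws by (8).

**The chance of following a point.** Fix $x\in T$. The numbers
$$m_k=\inf\{\|z\|:|z-x|\le r_k\},\qquad k\ge-1,$$
are nondecreasing and lie in $[0,1]$. For $k\ge0$, define $a_k>0$ by
$$\eta\,a_k^p=2^{p-1}\big(m_{k+2}-m_{k-1}+2^{-k}\big).$$
Telescoping gives $\sum_ka_k^p\le K$.

Suppose that $|X_k-x|\le r_k$, which is true for $k=0$. Put $y=R_k(X_k)$ and $t=m_{k+2}+2^{-k}\le2$. Since
$$B(x,r_k)\subset B(X_k,2r_k)\subset B(x,3r_k),$$
we have $\|y\|\le t$ and $|y-x|\le3r_k$. Choose $z$ with $\|z\|\le t$ and $|z-x|\le r_k/4$.

The midpoint of $y$ and $z$ lies in $B(x,2r_k)$, so $\|(y+z)/2\|\ge m_{k-1}$. Applying (1) to $y/t$ and $z/t$ gives
$$\eta\|y-z\|^p\le t^{p-1}(t-m_{k-1}),\qquad\text{hence}\qquad\|y-z\|\le a_k.$$
If $Z^k$ falls within $\frac14$ of $(z-y)/r_k$, then $|X_{k+1}-z|\le r_k/4$, and so $|X_{k+1}-x|\le r_{k+1}$. By (9), this has conditional probability at least $\exp(-K(1+(a_k/r_k)^{1/\alpha}))$.

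**Summation.** Put $c_j=a_j+r_j$, so that $\sum_jc_j^p\le K$. Multiplying the conditional probabilities and using (8), we get
$$L_k:=\log\frac1{\mu(B(x,3r_k))}\le K\sum_{j=0}^k(c_j/r_j)^{1/\alpha}.$$
Consequently, by summing a geometric series,
$$r_kL_k^\alpha\le K\Big(\sum_{j\le k}(2^{j-k}c_j)^{1/\alpha}\Big)^\alpha\le K\max_{j\le k}2^{(j-k)/2}c_j .$$
Split the integral over the intervals $[3r_k,6r_k]$ to conclude that
$$\int_0^\infty\rho^{p-1}\Big(\log\frac1{\mu(B(x,\rho))}\Big)^{\alpha p}d\rho\le K\sum_k(r_kL_k^\alpha)^p\le K\sum_k\sum_{j\le k}2^{(j-k)p/2}c_j^p\le K.\qquad∎$$

## 6. Two further theorems of [T94]

**Corollary D** ([T94, Theorem 1.2]). For every nonempty bounded $T\subset\mathbb R^n$,
$$\gamma_{1/2}(T)\le K\big(b(T)+\gamma_1(T,\|\cdot\|_\infty)\big).$$

*Proof.* Assume $0\in T$, and let $r_0>0$ be the Euclidean diameter of $T$. Khintchine's inequality, applied to two-point subsets, gives $r_0\le Kb(T)$. Use the Cauchy chain of Section 3 for the closed convex hull of $T$. The first inequality in (6) holds for every $r_0$, so $\sum_kr_kD_k\le Kb(T)$.

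Let $\lambda$ be a probability measure on $T$ with
$$\Gamma:=\sup_{x\in T}\int_0^\infty\log\frac1{\lambda(B_\infty(x,\rho))}\,d\rho<\infty,$$
where $B_\infty(x,\rho)=x+[-\rho,\rho]^n$. Let $Y_k$ be the Euclidean projection of $X_k$ onto the cube $B_\infty(\xi,r_k)$, where $(X,\xi)$ has law $P_x\otimes\lambda(\,\cdot\mid B_\infty(x,r_k))$. Let $\nu_k$ be the law of the same projection under $Q\otimes\lambda$.

Under the first law the cube contains $x$, so $|Y_{k,i}-x_i|\le r_k\min(e_{k,i},2)$. Since $\min(s,2)^2\le3\log(1+s^2)$ for $s\ge0$, the numbers in Lemma 3 satisfy
$$a_k\le3D_k+H_{k+1}+\log\frac1{\lambda(B_\infty(x,r_k))}.$$
Thus $\sum_kr_ka_k\le Kb(T)+2\Gamma$. Apply Lemma 3 and take the infimum over $\lambda$. ∎

Let $L$ be a compact Hausdorff space, and let $J$ be an operator from the real space $C(L)$ to a Banach space. Let $C_2^r(J)$, $C_2^g(J)$ and $\|J\|_{2,1}$ be the best constants in the bounds of $(\sum_i\|Jf_i\|^2)^{1/2}$ by, respectively,
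$$\mathbb E\Big\|\sum_i\varepsilon_if_i\Big\|_\infty,\qquad\mathbb E\Big\|\sum_iG_if_i\Big\|_\infty,\qquad\Big\|\sum_i|f_i|\Big\|_\infty .$$

**Corollary E** ([T94, Theorem 1.5]).
$$K^{-1}\big(C_2^g(J)+\|J\|_{2,1}\big)\le C_2^r(J)\le56\,C_2^g(J)+82\,\|J\|_{2,1}.$$

*Proof.* This is the standard deduction from a decomposition theorem. Of the three quantities in the definition, the first is at most the third, and at most $\sqrt{\pi/2}$ times the second. This gives the left inequality.

For the right inequality, let $f=(f_1,\dots,f_n)\ne0$ and $T=f(L)\cup-f(L)$. Then $b:=b(T)=\mathbb E\|\sum_i\varepsilon_if_i\|_\infty$. Theorem A gives a map $u$ on $T$ with $\|t-u(t)\|_1\le81b$ and $g(u(T))\le56b$. Replacing $u(t)$ by $(u(t)-u(-t))/2$ preserves both bounds, so we may take $u$ odd.

Choose a finite continuous partition of unity $(\phi_j)$ and points $s_j\in L$ such that $\|f(s)-f(s_j)\|_1\le b$ whenever $\phi_j(s)>0$. Put $f'=\sum_j\phi_j\,u(f(s_j))$. Then
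$$\mathbb E\Big\|\sum_iG_if_i'\Big\|_\infty\le56b,\qquad\Big\|\sum_i|f_i-f_i'|\Big\|_\infty\le82b .$$
Write $Jf_i=Jf_i'+J(f_i-f_i')$ and apply the triangle inequality. ∎

## References

[AB] J.-Y. Audibert and O. Bousquet, Combining PAC-Bayesian and generic chaining bounds, *J. Mach. Learn. Res.* 8 (2007), 863–889.

[BL] W. Bednorz and R. Latała, On the boundedness of Bernoulli processes, *Ann. of Math.* 180 (2014), 1167–1203.

[BMM] W. Bednorz, R. Martynek and R. Meller, A short proof of the Bernoulli decomposition theorem, arXiv:2609.21476.

[HWW] X. Hu, H. Wang and X. Wu, The decomposition theorem for canonical processes with log-concave tails, arXiv:2609.24301.

[L] J. Liu, Simple and sharp generalization bounds via lifting, arXiv:2508.18682.

[LZ] J. Liu and I. Zadik, A Bayesian proof of the Bernoulli theorem, arXiv:2608.11031.

[O] Short proof of the Bernoulli conjecture (2026), yangpliu.github.io/repo/bernoulli/paper.pdf, as cited in [LZ].

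[PW] Y. Polyanskiy and Y. Wu, *Information Theory: From Coding to Learning*, Cambridge University Press, 2025.

[PZ] R. Pathak and N. Zhivotovskiy, Gaussian width of convex sets via integral decompositions, projections, and the distribution of intrinsic volumes, arXiv:2603.02714.

[SWMG] J. Sohl-Dickstein, E. Weiss, N. Maheswaranathan and S. Ganguli, Deep unsupervised learning using nonequilibrium thermodynamics, *Proc. ICML*, 2015.

[T87] M. Talagrand, Regularity of Gaussian processes, *Acta Math.* 159 (1987), 99–149.

[T94] M. Talagrand, Constructions of majorizing measures, Bernoulli processes and cotype, *Geom. Funct. Anal.* 4 (1994), 660–717; arXiv:math/9406216.

[T21] M. Talagrand, *Upper and Lower Bounds for Stochastic Processes: Decomposition Theorems*, 2nd ed., Springer, 2021.

[vH] R. van Handel, Chaining, interpolation, and convexity II: The contraction principle, *Ann. Probab.* 46 (2018); arXiv:1610.05199.

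[Z] I. Zadik, A Bayesian proof and interpretation of Talagrand's majorizing measure theorem, arXiv:2605.30321.
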